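\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[parfill]{parskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[From Anosov flows to their skeleta]{From Anosov flows to their skeleta: the classification up to almost equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the Anosov flows with orientable foliations on closed 3-manifolds, transitive or not, up to almost equivalence.
The complete invariant is the skeleton, which records the closed stable and unstable leaves on the tori separating the basic sets and the way annuli pass from one torus to the next. The topology of the pieces between the tori leaves no further trace.
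The proof is via an h-principle: surgery along a dense Legendrian link turns a Legendrian flow into an Anosov flow, whose almost equivalence class is independent of the choices.
The case of an empty skeleton is the conjecture of Fried, Christy and Ghys.
\end{abstract}

\maketitle

\section{Introduction}

A flow on a closed 3-manifold is \textbf{Anosov} if the normal bundle of its orbits splits into a line bundle $E^s$ that the flow contracts and a line bundle $E^u$ that it expands. In this paper Anosov flows are smooth, their manifolds are connected, and $E^s$ and $E^u$ are orientable. Two flows are \textbf{almost equivalent}, written $\phi\sim\phi'$, if they become orbit equivalent once finitely many closed orbits are deleted from each.

Surgery along closed orbits \cite{Goo83,Fri83} produces many new Anosov flows within one almost equivalence class. One would like to know what is left when this freedom is factored out. For transitive flows the expected answer is that nothing is left.

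\begin{conj}[{Fried \cite{Fri83}, Christy \cite[Problem 3.54]{Kir97}, Ghys}]\label{conj}
All transitive Anosov flows with orientable foliations are almost equivalent.
\end{conj}

The work closest to ours is the following.
\begin{itemize}
\item The conjecture holds for suspensions and for many geodesic flows \cite{Fri83,DS19,Deh26}, for totally periodic flows, and for flows with a Birkhoff section of Penner type \cite{Tsa24b}.
\item Every pseudo-Anosov flow on a graph manifold, transitive or not, is almost equivalent to a totally periodic flow or to a suspension \cite{Tsa26}. This settles the conjecture on graph manifolds.
\item Barthelm\'e, Salmoiraghi and Tsang \cite{BST26} transform every transitive Anosov flow into a suspension, using a further operation, bicontact padding, besides surgery on closed orbits.
\end{itemize}

Non-transitive Anosov flows, first built by Franks and Williams \cite{FW80}, are plentiful \cite{BBY17} and fall into infinitely many almost equivalence classes. They have no Birkhoff sections. Even their individual attractors need not have one, as Christy's incoherent attractors show (see \cite{BBY17}).

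This article classifies all Anosov flows at once. By Brunella \cite{Bru93}, the basic sets can be separated by transverse tori. The \textbf{skeleton} of the flow consists of these tori, the closed leaves that the two foliations trace on them, and the passage of certain annuli from one torus to another (Definition \ref{def:skeleton}).

\begin{thm}\label{thm:main}
Two Anosov flows with orientable foliations on closed 3-manifolds are almost equivalent if and only if they have isomorphic skeleta.
\end{thm}

A transitive flow needs no tori, so the simplest case is the following.

\begin{cor}
Conjecture \ref{conj} is true.
\end{cor}

When all basic sets are attractors or repellers, no annuli pass between tori, and the invariant is a finite diagram.

\begin{cor}
Suppose every basic set of a non-transitive Anosov flow is an attractor or a repeller. Then its almost equivalence class is determined by the graph with a vertex for each basic set and a directed edge for each separating torus, together with the isotopy class of the union of the closed stable and unstable leaves on each torus, each leaf carrying its type and its orientations.
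\end{cor}

\subsection{Sketch of proof}

An Anosov flow is tangent to a contact structure. We cut along an annulus around a Legendrian curve transverse to the flow and reglue by a Dehn twist, and call this \textbf{twisting}. It is a form of horizontal Goodman surgery \cite{Tsa24a} and of Legendrian-transverse surgery \cite{Sal25}. The proof has three ingredients.

The first, Theorem \ref{thm:twist}, says that twisting inside a suitable region around one basic set preserves the almost equivalence class. For transitive flows this is due to Tsang \cite{Tsa24a}, and we follow his plan: homotope the curve to a closed orbit and treat each self-crossing near a closed orbit. In a non-transitive flow there may be no closed orbits where they are needed. We create them by auxiliary surgeries that intercept wandering orbits.

The second, Theorem \ref{thm:hprinciple}, is an h-principle. Replace the region around a basic set by any contact manifold carrying a Legendrian vector field, with no hyperbolicity assumed. Twisting along a dense enough link makes the result Anosov again. By the first ingredient, its class does not depend on the link, and survives homotopies of the vector field and contact surgeries. Eliashberg's classification of overtwisted structures then shows that it does not depend on the replacement at all. Legendrian surgeries were used to simplify the underlying manifold in \cite{BST26}, by a different mechanism.

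So two flows with isomorphic skeleta can be made identical around each basic set. The third ingredient, Proposition \ref{prop:glue}, extends this identification over the wandering orbits.

\section{Background}

We orient $E^s$ and $E^u$, and draw $E^s$ pointing right and $E^u$ pointing up. Everything we say has a symmetric version, obtained by reversing time and exchanging the two directions.

\subsection{Plugs}

A \textbf{filtration} is a finite union $\mathcal T$ of disjoint transverse tori, cutting $M$ into pieces called \textbf{plugs}, with two properties. Each plug contains exactly one basic set. The plugs can be ordered so that the flow crosses each torus from an earlier plug into a later one. Filtrations exist \cite{Bru93}. The weak foliations trace foliations $F^s$ and $F^u$ on $\mathcal T$.

Let $N$ be a plug with basic set $\Lambda$. A separatrix of a closed orbit of $\Lambda$ is \textbf{free} if it misses $\Lambda$. We use the following facts from \cite{BB02,BBY17}.
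\begin{itemize}
\item $W^s(\Lambda)$ meets each entrance torus of $N$ in a nonempty lamination, and $W^u(\Lambda)$ does the same on each exit torus. The flow gives a \textbf{transit} homeomorphism between the complements of these laminations.
\item The closed leaves of the laminations are the traces of the free separatrices. They are finite in number. Each has a \textbf{contracting orientation}, for which its holonomy is a contraction. Every other half-leaf spirals onto a closed leaf.
\end{itemize}
Applied to unions of plugs, the second fact shows that $F^s$ and $F^u$ also have finitely many closed leaves, each with a contracting orientation. Every other leaf joins the two ends of an annulus between closed leaves.

The free stable separatrices of $\Lambda$ cut the entrance tori of $N$ into \textbf{entrance annuli}. Such an annulus is \textbf{empty} if it misses $W^s(\Lambda)$, and \textbf{full} otherwise. A full annulus contains no closed leaf of $F^s$, so its leaves form a circle. The components of the complement of $W^s(\Lambda)$ in it are strips, called \textbf{gaps}. Exit annuli are defined symmetrically. Transit takes gaps to gaps and empty annuli to empty annuli.

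If $\Lambda$ is a single closed orbit, we call it \textbf{trivial}, and all annuli of $N$ are empty. Otherwise, a closed orbit of $\Lambda$ with a free separatrix is a \textbf{boundary orbit}. It has at most one free separatrix of each kind. Orbits that enter on one side of a free stable separatrix pass by the boundary orbit and leave along an unstable separatrix. The annulus on that side is empty exactly when the latter separatrix is free.

\subsection{Skeleta}

\begin{defn}\label{def:skeleton}
Two Anosov flows have \textbf{isomorphic skeleta} if, for some filtrations $\mathcal T,\mathcal T'$ and some orientations of the bundles, there are a bijection between the plugs and a homeomorphism $h:\mathcal T\to\mathcal T'$ such that:
\begin{enumerate}
\item $h$ takes the entrance and exit tori of each plug to those of the corresponding plug;
\item $h$ matches the closed leaves of $F^s$, and those of $F^u$, preserving their orientations, coorientations and contracting orientations;
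\item $h$ matches full annuli with full annuli and empty annuli with empty annuli, and it conjugates the transit maps on the empty ones.
\end{enumerate}
\end{defn}

Such an $h$ matches the boundary orbits and the trivial basic sets. By (2), it also respects whether a free separatrix points left or right, up or down.

\begin{prop}\label{prop:necessary}
Almost equivalent Anosov flows have isomorphic skeleta. In particular they have the same number of basic sets.
\end{prop}
\begin{proof}
An almost equivalence $F$ matches the deleted orbits, since they are the ends, and it matches the other closed orbits. So it takes the stable manifold of each closed orbit to that of the corresponding one. These manifolds are dense, so $F$ preserves the stable foliation, and likewise the unstable one. Its domain is connected, so we can orient the bundles in such a way that $F$ preserves orientations.

A nontrivial basic set has a dense orbit, so $F$ takes it into a single basic set, and the same holds for $F^{-1}$. Hence $F$ matches basic sets. A filtration $\mathcal T$ misses all closed orbits. Pushing $F(\mathcal T)$ slightly along the flow makes it a smooth filtration, and the resulting map $h$ satisfies (1)--(3).
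\end{proof}

\subsection{Legendrian flows}

A \textbf{Legendrian flow} is an oriented contact structure $\xi$ with a nonvanishing vector field $X$ tangent to it, taken up to time change. Put $\nu=TM/\R X$ and let $\ell\subset\nu$ be the oriented line $\xi/\R X$. The contact condition says that $\ell$ turns relative to the linearized flow. We orient $\nu$ so that it turns clockwise. Locally, $M$ is then an open subset of the space of directions on the orbit space. So every diffeomorphism of local orbit spaces lifts to a local isomorphism of Legendrian flows.

A Legendrian path is \textbf{admissible} if its velocity projects to the positive half of $\ell$. It is determined by its \textbf{front}, its image in the orbit space. If an admissible path joins $p$ to $q$, then nearby admissible paths join all nearby pairs of points. A \textbf{broken} curve consists of admissible arcs and of orbit segments, run in either direction. The orbit segments are the corners of its front. Rounding the corners turns broken curves into admissible curves. This can be done in families, and it preserves embeddedness.

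A Legendrian flow is \textbf{hyperbolic} if $X$ is Anosov and $\ell$ lies in the open quadrant between $E^s$ and $E^u$. Along each orbit, $\ell$ then sweeps out this quadrant, from $E^u$ in the past to $E^s$ in the future. Every Anosov flow can be made a hyperbolic Legendrian flow \cite{Mit95}.

A \textbf{Lyapunov form} is a quadratic form $Q$ on $\nu$ that vanishes on $\ell$ and whose derivative $\dot Q$ along the flow is positive definite. Such a form is nondegenerate and indefinite.

\begin{lem}
A hyperbolic Legendrian flow has a smooth Lyapunov form.
\end{lem}
\begin{proof}
Let $\iota:E^u\to E^s$ be the map with graph $\ell$, and choose norms that make it an isometry. For $u\in E^u$ put
\[G(u)=\int_{-\infty}^0|d\phi_tu|^2\,dt+\int_0^\infty|d\phi_t\iota u|^2\,dt .\]
As $\ell$ turns, $\iota$ grows relative to the flow at some logarithmic rate $r>0$. The boundary terms cancel on differentiating. So $G(u)$ increases at the rate $2r\int_0^\infty$, and for $s\in E^s$, $G(\iota^{-1}s)$ decreases at the rate $2r\int_{-\infty}^0$. Thus $Q(u+s)=G(u)-G(\iota^{-1}s)$ works. Write $Q=\alpha\beta$ with $\ker\alpha=\xi$, and smooth $\beta$, approximating also its derivative along $X$.
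\end{proof}

Conversely, we will use the standard cone criterion \cite{Lew80}. A flow is Anosov if some bounded, uniformly nondegenerate, indefinite form on $\nu$ satisfies $Q(d\phi_Tv)-Q(v)\ge c|v|^2$ for some $T,c>0$.

\section{Twisting}

\subsection{Bands}

A \textbf{band} is an embedded annulus $\{t=0\}$ in a \textbf{box} with coordinates $(x,y,t)\in\R/\Z\times[0,1]\times[-t_0,t_0]$, in which
\[X=\partial_t,\qquad \xi=\ker(dy+t\,dx),\]
and $\partial_x$ is positive. Its \textbf{circles} $\{y=\text{const}\}$ are admissible. Every admissible knot is a circle of a band.

A \textbf{profile} of \textbf{weight} $m\in\Z_{>0}$ is a smooth nondecreasing surjection $\tau:[0,1]\to[0,m]$ that is flat at both ends. To \textbf{twist}, cut along the band and glue $(x,y)$ on the early side to $(x+\tau(y),y)$ on the late side. The lift of this map to the space of directions makes the result a smooth Legendrian flow.

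\begin{lem}\label{lem:steep}
Consider bands with disjoint boxes in a Legendrian flow on a closed manifold. Let $Q$ be a Lyapunov form that is smooth on $M$ cut along the bands, and continuous across each band outside a compact set $J$ of interior circles. For each band there is a constant $\lambda$, depending only on $Q$ in its box, with the following property. Suppose every profile is \textbf{steep}, meaning that
\[\tau'\ge\lambda\dist(\tau,\Z)\ \text{ everywhere},\qquad\tau'\ge\lambda\ \text{ on }J.\]
Then the twisted flow is hyperbolic, and $Q$ is positive on its $E^u$ and negative on its $E^s$. On a band where $Q$ is continuous and independent of $x$, any profile may be used and no box is needed.
\end{lem}
\begin{proof}
On a band write $Q(p\partial_x+q\partial_y)=fpq+hq^2$. Here $f=\dot Q(\partial_x)>0$. Let $-$ and $+$ denote the values before and after the twist, so that $p^+=p^-+\tau'q$. With either choice of sign, $Q$ jumps by
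\[(f^\pm\tau'+h^+-h^-)q^2+(f^+-f^-)p^\mp q .\]
This is nonnegative in the last case of the lemma. For a steep profile, $f^+-f^-$ and $h^+-h^-$ are $O(\min(1,\tau'/\lambda))$. Completing the square, the jump is at least $-O(1/\lambda)\min(|p^-|,|p^+|)^2$. For large $\lambda$, this loss is less than half of what $Q$ gains in either half of the box. So the cone criterion applies. Summing the increments of $Q$ over the past or the future gives its signs on $E^u$ and $E^s$. In particular neither line equals $\ell$.
\end{proof}

Fix a profile $\tau_0$ of weight one with $\tau_0'>0$ on $(0,1)$ and $\tau_0'/\min(\tau_0,1-\tau_0)\to\infty$ at both ends. Then $m\tau_0$ is steep for large $m$. If $J$ is empty, it becomes steep for any $m$ once it is squeezed into a thin sub-band, and squeezing preserves steepness.

So let $\psi$ be hyperbolic, and let $L$ be an embedded admissible or broken link with a weight on each component. Twisting along thin bands gives a hyperbolic flow $\psi_L$. By structural stability, its orbit equivalence class depends only on the weights and on the admissible isotopy class of $L$. For disjoint links, $(\psi_L)_{L'}=\psi_{L\cup L'}=(\psi_{L'})_L$.

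\subsection{Moves near a closed orbit}

Let $\gamma$ be a closed orbit of a hyperbolic Legendrian flow $\psi$. After a $C^\infty$-small perturbation, which by Gray's theorem may be taken to fix $\xi$, Sternberg's theorem makes the holonomy of $\gamma$ linear. It is then the time one map $g$ of $g^t(x,y)=(e^{-at}x,e^{bt}y)$, with $a,b>0$. A neighborhood of $\gamma$ is the quotient by $g$ of the space of points near the origin equipped with a positive slope. The map $g$ multiplies slopes by $e^{a+b}$.

In the quadrant $x<0<y$, the orbits of $g^t$ are the convex level curves of $\rho=\log y+\frac ba\log|x|$. They lift to the circles of a long band $\mathcal A$. The circles with $\rho\ll0$, and their counterparts in the opposite quadrant, are the \textbf{Goodman curves} of $\gamma$. A broken curve near $\gamma$ made of one turn of an orbit and one short straight arc has an inscribed polygon as its front. It is therefore isotopic to a Goodman curve.

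For transitive flows the next lemma is due to Shannon \cite{Sha20}.

\begin{lem}\label{lem:goodman}
If $e$ is a Goodman curve, with any weight $m$, then $\psi_e\sim\psi$.
\end{lem}
\begin{proof}
Use suspension coordinates, in which $X=\partial_\theta-ax\partial_x+by\partial_y$. The passage through the quadrant, from $x=-1$ to $y=1$, adds $-\rho/b$ to $\theta$. After twisting it adds $-\rho/b+m\sigma(\rho)$, where $\sigma$ decreases from $1$ to $0$. This equals $-j(\rho)/b$, where $j(\rho)=\rho-bm\sigma(\rho)$ is an increasing diffeomorphism. The steepness condition is scale invariant to first order at $\gamma$, so we may translate $\sigma$ as far toward $\rho=-\infty$ as we like.

Fix a large $T$ and modify $X$ in this quadrant as follows. During the first $T$ units of the passage, add a multiple of $y\partial_y$ that moves $\rho$ to $j(\rho)$. During the last $T$ units, add a multiple of $x\partial_x$ that moves it back. The coefficients and their derivatives in $\rho$ are $O(1/T)$. If $\sigma$ has been translated far enough, the new field $X'$ therefore differs from $X$ by a field with Lipschitz norm $O(1/T)$, vanishing on the axes. Structural stability holds for such perturbations, since shadowing and the cone estimates for expansivity only involve difference quotients. So $X'$ is orbit equivalent to $X$.

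Finally, $X'$ and $\psi_e$ agree outside the quadrant and have the same passage map. Match their passages by time from the entrance at the start, by time to the exit at the end, and linearly in the middle third. This is an orbit equivalence off $\gamma$.
\end{proof}

\begin{lem}\label{lem:slide}
Suppose an embedded broken link $L$ meets $\gamma$ exactly in one of its orbit segments. Let $L'$ be obtained by replacing this segment with the complementary segment of $\gamma$. Then $\psi_L\sim\psi_{L'}$.
\end{lem}
\begin{proof}
By symmetry, assume that $L$ runs forward along $\gamma$. We may take its front to arrive at the origin along a ray $I$ of slope $s_I$ and to leave along a ray $O$ of slope $s_O$, where $e^{-a-b}s_I<s_O<s_I$. The front of $L'$ is $I\cup gO$.

Twist with weight one along a Goodman curve $e\subset\mathcal A$ very close to $\gamma$. The gluing map is $g^{\tau(\rho)}$. In $\psi_e$ consider the following curves, indexed by $\rho$. Let $u$ be the point where the level curve $\rho$ has slope $s_I$. Arrive at $u$ along the tangent line and cross $\mathcal A$. Leave from $g^{\tau(\rho)-1}u$ along the tangent line there. Just after crossing the $y$-axis, turn to slope $s_O$. Far from the origin, join the two ends to $I$ and $O$ by small perturbations.

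Each of these curves is embedded. Indeed its slopes lie in a single period $[e^{-a-b}s_I,s_I]$, and its corner lies in a quadrant that the incoming line does not visit.

Where $\tau=1$, the curve is isotopic to $L$, and it misses the part of $\mathcal A$ between $e$ and $\gamma$. Where $\tau=0$ and $\rho\ll0$, it is close to $L'$. Moving its corner through the origin into the quadrant $y<0<x$ is an isotopy away from $e$, and takes it off $\mathcal A$. So at both ends of this isotopy, $e$ is a Goodman curve of the flow twisted along the link. Now apply Lemma \ref{lem:goodman} twice.
\end{proof}

\begin{lem}\label{lem:crossing}
Let $L_s$ be a generic homotopy of admissible links with a single double point, occurring at $s=0$. If $L_0$ meets $\gamma$ in the double point and nowhere else, then $\psi_{L_{-1}}\sim\psi_{L_1}$.
\end{lem}
\begin{proof}
The two fronts are tangent at the origin. Increase the curvature of the more convex one until it has a small corner there. That strand now contains a short segment of $\gamma$, and the other strand passes through this segment as $s$ passes through $0$. For small $s\ne0$, apply Lemma \ref{lem:slide} to the segment. The resulting links $L_s'$ no longer contain it. So they are embedded for all small $s$, including $s=0$, and are isotopic to each other.
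\end{proof}

\section{Twisting near one basic set}

In this section $\psi$ is a hyperbolic Legendrian flow, and $N$ is a plug whose basic set $\Lambda$ is nontrivial. Let $\Gamma$ be the set of boundary orbits. If $\psi$ is transitive, let $\Gamma$ instead consist of one arbitrary closed orbit.

\subsection{Fences}

A full entrance annulus can be pushed forward along the flow, near its two ends, to become the interior of a compact transverse annulus $\Sigma\subset\intr N$. The two \textbf{sides} of $\Sigma$ are circles on the unstable separatrices of the boundary orbits at those ends. We call $\Sigma$ an \textbf{entrance section}. Its stable leaves cross it from the left side to the right side. We call the leaves of $\xi\cap T\Sigma$ its \textbf{rungs}. Exit sections are symmetric.

A \textbf{fence} is a choice of disjoint sections, one for each full annulus, such that entrance sections precede exit sections along orbits and every rung crosses its section from side to side. Remove from $N$ the orbits in $\Gamma$, the free separatrices, the orbits through empty annuli, all points on or upstream of an entrance section, and all points on or downstream of an exit section. What is left is an open set $Y$, the \textbf{enclosure}. Its frontier consists of the sections, the orbits in $\Gamma$, and the pieces of separatrix between them.

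An orbit segment with both ends in $Y$ lies in $Y$. The backward orbit of a point of $Y$ either lies in $W^u(\Lambda)$ or crosses the interior of an entrance section. A fence can always be moved slightly outward or inward along the flow.

\begin{lem}\label{lem:fence}
Fences exist, with any prescribed germs along sides close to $\Gamma$. By pushing an entrance section upstream in a thin zone next to one side, we can change the map along rungs from left side to right side into any orientation-preserving diffeomorphism.
\end{lem}
\begin{proof}
Start with sections close to $\partial N$ and the free separatrices. They are in the right order. Let $\sigma$ be a stable leaf of an entrance section $\Sigma$ that lies in the stable manifold of a closed orbit not in $\Gamma$. Its forward orbit stays away from the exit sections. After a long time $\sigma$ is very short, and next to it there is a short admissible arc joining the two separatrices through the sides of $\Sigma$. Projected back to $\Sigma$, this arc is embedded and close to $\sigma$. Push $\Sigma$ forward near $\sigma$ until it contains the arc.

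We can undo the push in a thin zone along the sides, because every positive direction is transverse to them. One rung now crosses $\Sigma$. So no rung is closed, and by the Poincar\'e--Bendixson theorem all of them cross. Treat the exit sections symmetrically.

For the second statement, take coordinates on $\Sigma$ in which the side is $x=0$ and the rungs are $y=\text{const}$. Pushing upstream replaces the rung direction by any direction between it and $E^u$. Since $E^u$ is tangent to the side, all slopes $0\le dy/dx\le c/|x|$ are available, for some $c>0$. Since $\int dx/|x|$ diverges, any monotone isotopy of the circle can be realized. Every orientation-preserving circle diffeomorphism is the end of such an isotopy.
\end{proof}

Here we used that $E^s$ and $E^u$ are $C^1$ as subbundles of $\nu$ \cite{Has94}. We use this again in the next proof.

\begin{lem}\label{lem:cross}
If $L\subset Y$, then the stable leaves of $\psi_L$ cross every entrance section from side to side.
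\end{lem}
\begin{proof}
The closed cone of positive directions between $E^s_\psi$ and $\ell$ is invariant under the backward flow. On a band it has the form $dx/dy\le\kappa(x,y)$, with $\kappa$ Lipschitz. For a steep enough profile, $\kappa(x+\tau,y)-\tau'\le\kappa(x,y)$. So the cone is also invariant under the inverse twist, and hence contains the stable direction of $\psi_L$. In the universal cover of a section, a curve tangent to the cone is trapped in the compact region between a rung and a stable leaf of $\psi$. It therefore reaches both sides.
\end{proof}

\subsection{Creating closed orbits}

For each entrance section, choose an orbit that crosses its right side and is forward asymptotic to the boundary orbit at its left end. It exists because the stable manifold of that boundary orbit is dense in $W^s(\Lambda)$. Make the symmetric choice for each exit section. We call these orbits the \textbf{bridges}.

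\begin{lem}\label{lem:create}
Let $C\subset Y$ be compact and disjoint from the bridges. Let $L\subset\intr C$ be a weighted link, and let $O\subset Y$ be open and nonempty. There is a weighted link $S$, disjoint from $C$ and from the bridges, such that:
\begin{enumerate}
\item $\psi_S\sim\psi$ and $\psi_{L\cup S}\sim\psi_L$;
\item $\psi_S$ has a fence, with the same bridges, whose enclosure contains $Y$ and $S$;
\item a closed orbit of $\psi_S$ meets $O$.
\end{enumerate}
Its bands may be taken arbitrarily thin and its profiles arbitrarily steep.
\end{lem}
\begin{proof}
We first arrange that $O$ meets the unstable manifold of a closed orbit of $\Lambda$. If $O$ meets $W^u(\Lambda)$, this is already so. Otherwise take $p\in O$. Its backward orbit crosses an entrance section $\Sigma$. Let $\omega$ be the bridge of $\Sigma$, and let $\gamma\in\Gamma$ be the orbit at its left end. Move $\Sigma$ slightly upstream. By Lemma \ref{lem:fence}, arrange that the rung through the orbit of $p$ ends at the point $w=\omega\cap\Sigma$. Extend $\Sigma$ a little past its sides.

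Consider either of the flows $\psi$ and $\psi_L$. By Lemma \ref{lem:cross}, the stable leaf $\sigma$ through $w$ crosses $\Sigma$. Its points converge to $\gamma$ along the stable separatrix that is not free. So points close to $\sigma$, on one side of it, pass by $\gamma$ and first return to $\Sigma$ just outside its left side.

Work in the universal cover of $\Sigma$, and let $P_k$ be the branch of this return map that makes $k$ turns around $\gamma$. For large $k$, the inclination lemma shows that $P_k$ takes a thin strip along $\sigma$ hyperbolically onto a thin strip along the left side. Both strips are transverse to the rungs. So the points $u$ that lie on the same rung as $P_k(u)$ form an arc $C^1$-close to $\sigma$. This arc contains the fixed point of $P_k$, near its left end.

For $u$ to the right of the fixed point, the orbit segment from $u$ to $P_k(u)$ and the piece of rung between them form an embedded broken curve. As $u$ tends to the fixed point, this curve is isotoped to a Goodman curve.

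Let $S$ be the curve given by a point $u$ close to $w$. As $k\to\infty$, it accumulates only on the chosen rung, $\omega$, $\gamma$, and the separatrix upstream of $\Sigma$. So for large $k$ it misses $C$, and it is the same curve for $\psi$ and for $\psi_L$. Lemma \ref{lem:goodman} now gives (1), for any weight. After a perturbation, $S$ misses the bridges.

Move the fence outward past $S$. By (1) and Proposition \ref{prop:necessary}, $N$ still contains exactly one basic set. By Lemma \ref{lem:cross} and the presence of the bridges, the sections still come from full annuli. This gives (2).

The rung in $S$ passes close to the orbit of $p$. So a thin band around $S$ intercepts the backward orbits of an open subset of $O$. The band is also crossed by the left side of $\Sigma$, which lies in $W^u(\gamma)$. The twist with profile $m\tau_0$ winds this arc $m$ times around the band, and it becomes dense there as $m\to\infty$. For large $m$, therefore, $W^u(\gamma)$ meets $O$.

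We now have $p'\in O$ in the unstable manifold of a closed orbit of the basic set. If the forward orbit of $p'$ stays in $N$, then $p'$ lies in the basic set. Otherwise it crosses an exit section, and we make the symmetric construction there. Choose the new band to miss the backward orbit of a short unstable segment through $p'$. The forward orbit of this segment crosses the new band transversally to its circles. So for large weight, the segment meets the stable manifold of a boundary orbit. In both cases $O$ meets the basic set, in which closed orbits are dense.
\end{proof}

\subsection{Invariance under twisting}

\begin{thm}\label{thm:twist}
If $L$ is a weighted admissible link in the enclosure of a fence, then $\psi_L\sim\psi$.
\end{thm}
\begin{proof}
Perturb $L$ off the bridges. Let $V\subset Y$ be a union of boxes around thin bands for $L$, also off the bridges.

\emph{Step 1: closed orbits along $L$.} Fix a Lyapunov form $Q$ for $\psi$. In this step, all auxiliary twists are steep for $Q$ and have disjoint boxes away from $V$. By Lemma \ref{lem:steep}, $Q$ remains positive on $E^u$ and negative on $E^s$, and it increases through $V$. So on the bands of $L$, these two directions stay in fixed disjoint cones transverse to the circles.

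Hence there are $R$ and a small $d$, independent of the auxiliary twists, with the following property. Let $z,z'$ be points of a band, near $L$ and at most $2d$ apart. Translate the unstable segment of radius $Rd$ at $z$ by any fraction of $z'-z$, in the band coordinates. Then it crosses the stable segment of radius $Rd$ at $z'$ once, transversally.

Mark points along $L$ about $d$ apart. Apply Lemma \ref{lem:create} near each of them, starting with $C=V$ and adding each new box and closed orbit to $C$. We get a flow $\psi^1$ with $\psi^1\sim\psi$ and $\psi^1_L\sim\psi_L$. In it, distinct closed orbits $\gamma_i$ cross the bands at points $z_i$ very close to the marked points.

\emph{Step 2: a homotopy to Goodman curves.} We work in $\psi^1$ and describe the moves for one component of $L$. Isotope it to the polygon with vertices $z_i$ and sides $v_i=z_{i+1}-z_i$. A small homotopy makes it run backward along $\gamma_i$ for a short time. The move of Lemma \ref{lem:slide} then inserts one forward turn around $\gamma_i$. Alternating these two operations, we reach the broken curve that runs $k$ times around each $\gamma_i$ and then jumps by $v_i$.

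For large $k$, the holonomy along $k$ turns of $\gamma_i$ takes a thin strip along the stable segment at $z_i$ hyperbolically onto a thin strip along the unstable segment at $z_i$. Follow it by the translation by $s_iv_i$, where $0\le s_i\le1$. By the choice of $d$, the cyclic composition of these maps has a unique fixed point, which depends continuously on the $s_i$. This gives a family of broken curves with jumps $s_iv_i$.

When all $s_i=1$, we have the curve reached above. When all $s_i=0$, we have a closed orbit. When one $s_i$ is small and the others vanish, we have a curve isotopic to a Goodman curve of that orbit. For large $k$, the closed orbits obtained from the components of $L$ are primitive and distinct.

All orbit segments in this family begin and end in $V$. So they lie in the enclosure of $\psi^1$ and miss the bridges. Round the corners and make the homotopies generic. Then $L$ is taken to a union of Goodman curves by isotopies, by moves as in Lemma \ref{lem:slide}, and by finitely many passages through a double point. All of this happens in a compact subset of the enclosure that misses the bridges.

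\emph{Step 3: closed orbits at the double points.} Let $C$ be a compact neighborhood of that set, of $V$, and of the closed orbits used in Step 2. By perturbing the homotopy within $C$, each double point can be moved anywhere in a small open set. Apply Lemma \ref{lem:create} to these open sets in turn, adding each new closed orbit to $C$. We get a flow $\psi^2$ with $\psi^2\sim\psi^1$ and $\psi^2_L\sim\psi^1_L$.

Step 2 is unchanged in $\psi^2$, and now each double point can be put on a closed orbit that otherwise misses the link. Lemmas \ref{lem:goodman}, \ref{lem:slide} and \ref{lem:crossing} give $\psi^2_L\sim\psi^2$.
\end{proof}

\section{Formal flows}

Fix a hyperbolic Legendrian flow $\phi$, with $N$, $\Gamma$, a fence and its enclosure $Y$ as in the previous section. Let $K\subset Y$ be the complement of a thin regular neighborhood of the frontier of $Y$. We take the neighborhood so thin that every orbit in $Y$ meets $\intr K$, and the only complete orbits in $N\setminus K$ are those in $\Gamma$. The manifold $Y$ is connected by Lemma \ref{lem:control}(1) below, and hence so is $K$.

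A \textbf{formal flow} $\X$ is a Legendrian flow obtained from $\phi$ by replacing $K$ with any compact connected piece that agrees with it near the boundary. We keep the names $K$, $Y$, $N$ for the modified sets. A \textbf{homotopy} of formal flows is a deformation of $X$ within $\xi$, supported in $\intr K$. Our aim is to attach an almost equivalence class to each formal flow, and to show that it is always the class of $\phi$.

\subsection{Controllability}

A formal flow is \textbf{controllable} if any two points of $Y$ are joined by an admissible path in $Y$. It is enough to find broken paths that contain an admissible arc.

\begin{lem}\label{lem:control}
\begin{enumerate}
\item The flow $\phi$ is controllable.
\item Every formal flow becomes controllable after a $C^0$-small homotopy. Two controllable flows that are homotopic are homotopic through controllable flows.
\end{enumerate}
\end{lem}
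\begin{proof}
(1) Fix a closed orbit $\gamma_0\subset Y$. A short admissible arc from any point of $Y$ meets either $W^s(\gamma_0)$ or an orbit that goes on to an exit section. In the second case, follow that orbit almost to the section. Then follow a rung of a parallel section slightly past its end, where it meets $W^s(\gamma_0)$. So from every point we can reach an open set that meets $W^s(\gamma_0)$. Symmetrically, every point can be reached from an open set that meets $W^u(\gamma_0)$. By the inclination lemma, an orbit segment joins the first open set to the second.

(2) Let $X_s$ be a homotopy, possibly constant. Every orbit in $Y$ meets $\intr K$. By compactness, there are $\eta>0$ and open sets $O_1,\dots,O_n\subset\intr K$ with the following property. Suppose $X'$ is within angle $\eta$ of some $X_s$ and is unchanged outside $K$. Then from each point of $K$, paths admissible for $X'$ lead to all points of some $O_i$, and such paths lead to it from all points of some $O_j$. So $X'$ is controllable as soon as it has an admissible knot meeting every $O_i$. Call such a knot a \textbf{witness}.

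The directions in $\xi$ within angle $\eta/10$ of $\pm X_s$ form a symmetric family that spans $\xi$. By Chow's theorem, some piecewise smooth loop in $\intr K$ with these directions meets every $O_i$. Smooth each corner by turning through the positive side of $X_s$. A $C^1$-small perturbation closes the loop up again and makes it embedded. Rotating $X_s$ by less than $\eta/3$ near the loop makes it a witness. Since $\eta$ may be taken small, this proves the first claim.

For the second, do this for finely spaced values of $s$, with consecutive witnesses disjoint. At the two ends, use the given fields and witnesses of their own. To pass from one field to the next, first change it near the second witness and then elsewhere. Every intermediate field has a witness.
\end{proof}

\subsection{Nets}

A \textbf{net} of \textbf{mesh} $\delta$ is a finite set $B$ of disjoint bands, contained in the union of $Y$ and the fence, such that:
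\begin{enumerate}
\item[(N1)] every orbit segment of length $\delta$ starting in $K$ meets the interiors of three different bands;
\item[(N2)] for every $\gamma\in\Gamma$, each band is crossed from edge to edge by an arc whose backward orbit converges to $\gamma$ without meeting $K$ or a band, and by an arc whose forward orbit does so;
\item[(N3)] each section has a rung that lies in the interior of a band, with a neighborhood in the section.
\end{enumerate}

To \textbf{slit} a band is to delete thin neighborhoods of finitely many interior circles. Suppose $\delta$ is small. Then two circles met by one orbit segment of length $\delta$ have transverse fronts there, so there are finitely many such crossings. A generic circle of a third band misses the orbit segments through them. Hence \emph{generic slitting lowers the number of bands in (N1) by at most two.}

\begin{lem}\label{lem:nets}
A controllable formal flow has nets of arbitrarily small mesh. Given finitely many nets, the new net can be chosen disjoint from generic slittings of them.
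\end{lem}
\begin{proof}
In a chart with $\xi=\ker(dy+t\,dx)$, a \textbf{lens} is the union of the lifts of the fronts $y=f(x)+s\,b(x)$, $|s|\le1$, where $b$ is a bump function. We first choose finitely many disjoint lenses, off the given nets, whose interiors meet each segment in (N1) five times. To do so, cover $K$ by finitely many short flow boxes and treat them in turn. In each, cover a cross-section by the shadows of tiny, nearly flat lenses, with bounded overlap. Place these at heights that avoid one another and all earlier surfaces, and repeat five times.

Take also an unused rung of each section, slightly prolonged. By controllability, we can extend each of these rungs, and the central arc of each lens, to an admissible knot. Route each knot across a stable and an unstable separatrix of every $\gamma\in\Gamma$, close to $\gamma$. For generic choices the knots are disjoint. They miss the half-orbits from these crossings to $\Gamma$. Apart from their central arcs, they meet the lenses and the given nets transversally, on finitely many generic circles.

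Thicken each knot to an immersed band that nearly coincides with its lens and is very thin elsewhere. This amounts to replacing $b$ by $b+\epsilon$. The bands meet each other, themselves and the given nets only near those finitely many points. Slitting the thick parts there leaves a net, disjoint from slittings of the given ones.
\end{proof}

Write $\X_B$ for the result of twisting along all bands of $B$.

\begin{lem}\label{lem:anosov}
For each formal flow $\X$ there is $\delta>0$ with the following property. Let $B$ be a net of mesh at most $\delta$, or a generic slitting of one. If the weights are large and the profiles are steep enough, then $\X_B$ is hyperbolic. Moreover $N$ contains exactly one basic set of $\X_B$, and it has the same full and empty annuli as for $\phi$.
\end{lem}
\begin{proof}
Extend a Lyapunov form $\alpha\beta$ of $\phi$ over $K$ to a form $Q_0=\alpha\beta$ with $\ker\alpha=\xi$ and with $\beta$ nonzero on $\ell$. Then $\dot Q_0$ is positive on $\ell$. So for some constant $D$, the form $\dot Q_0+D\alpha^2$ is positive definite on $K$.

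Choose a smooth function $\chi$ on the bands, with values in $[0,1]$ and compact support in their interiors, such that each segment in (N1) meets $\{\chi=1\}$. Let $\Pi_p(t)$ be the product of the values of $1-\chi$ at the crossings made by the orbit of $p$ during the time interval $(0,t)$. Let $\zeta$ decrease smoothly from $1$ on $[0,\delta]$ to $0$ on $[2\delta,\infty)$, and put
\[w(p)=\int_0^\infty\zeta(t)\Pi_p(t)\,dt,\qquad Q=Q_0-Dw\alpha^2 .\]
The function $w$ is smooth on $M$ cut along the bands, and it jumps only on the support of $\chi$. It satisfies
\[0\le w\le2\delta,\qquad\dot w=-1+\int_0^\infty|\zeta'|\Pi_p\,dt\le0,\qquad\dot w=-1\text{ on }K.\]
For small $\delta$ it follows that $\dot Q>0$. By Lemma \ref{lem:steep}, $\X_B$ is hyperbolic.

On a band, the stable and unstable leaves are graphs over $y$. The signs of $Q$ bound $dx/dy$ from below for unstable leaves on the early side, and from above for stable leaves on the late side. These bounds do not depend on the weight. So for large weight, the twist makes every unstable leaf of the band meet every stable leaf of it. By (N2), the orbits in $\Gamma$ and all basic sets that meet a band then lie on a common cycle. So they form one basic set $\Lambda$. A basic set in $N$ that misses the interiors of the bands misses $K$, by (N1), and so it lies in $\Gamma$.

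Finally, take the band given by (N3) for an entrance section. On its early side, a stable arc from (N2) winds many times around it. That arc therefore crosses the section from side to side. So the corresponding annulus is still a full annulus of $\Lambda$. Exit annuli are symmetric, and the empty annuli are untouched.
\end{proof}

\begin{prop}\label{prop:class}
For a controllable formal flow $\X$, the almost equivalence class of $\X_B$ is the same for all nets $B$ of small mesh, with profiles $m\tau_0$ of large weights. It is invariant under homotopy, so it defines a class $[\X]$ for every formal flow. This class is unchanged by a twist of weight one along an admissible knot in $\intr K$.
\end{prop}
\begin{proof}
Let $B$ and $B'$ be disjoint systems as in Lemma \ref{lem:anosov}, with profiles steep for both of the forms constructed there. Using the form for $B$, we can squeeze the profiles on $B'$ without losing hyperbolicity. So $\X_{B\cup B'}$ is $\X_B$ twisted along the core link of $B'$. After moving the fence slightly outward, Theorem \ref{thm:twist} gives $\X_{B\cup B'}\sim\X_B$. By symmetry, $\X_B\sim\X_{B'}$.

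Generic slitting does not change the flow when the weights are large. To see this, build the form $Q$ from the slit system. Each slit contains a circle on which the profile is an integer. Flatten the profile on a very short interval around that circle, then widen the interval until it is the slit. This can be done through steep profiles, so structural stability applies. By Lemma \ref{lem:nets}, any two nets can now be compared with a third. This proves the first claim.

A net for $X$ is also a net for all nearby fields, and the form $Q$ can be chosen to vary continuously with the field. So one steepness condition serves them all. Structural stability shows that the class is locally constant, and Lemma \ref{lem:control}(2) gives the second claim.

Let $c$ be an admissible knot in $\intr K$. We may assume that $\X$ is controllable. Fix a small box around $c$. By compactness, the points of $K$ outside this box can be joined to and from a base point by admissible paths that all miss some thin band $A$ around $c$. Every other point of $Y\setminus A$ flows to such a point without crossing $A$. So $Y\setminus A$ is controllable. The proof of Lemma \ref{lem:nets} then gives a system $B$ disjoint from $A$ that is a net of small mesh for both $\X$ and $\X_A$.

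In the proof of Lemma \ref{lem:anosov} for $\X$, choose $Q_0=(dy+t\,dx)(dx+t\,dy)$ near $A$. This form already has $\dot Q_0>0$ there. So we may multiply $w$ by a fixed cutoff function vanishing near $A$, which changes $\dot Q$ by $O(\delta)$. Then $Q$ is independent of $x$ on $A$, and any profile on $A$ is allowed in Lemma \ref{lem:steep}. Squeezing that profile, we obtain $(\X_A)_B=(\X_B)_c\sim\X_B$ from Theorem \ref{thm:twist}.
\end{proof}

\subsection{The h-principle}

We quote three facts.
\begin{enumerate}
\item[(a)] Consider the plane fields on a compact 3-manifold that agree with a given contact structure near an overtwisted disc and near a closed set with connected complement. The inclusion of the contact structures into this space is a weak homotopy equivalence \cite{Eli89}, \cite[Theorem 1.2]{BEM15}.
\item[(b)] Contact $(+1)$-surgery on both components of the Hopf link of standard Legendrian unknots gives $S^3$. By the formula of \cite{DGS04}, the new structure has $d_3=\frac14(0-0-2\cdot3)+2=\frac12$, while the standard one has $d_3=-\frac12$. So it is overtwisted, and the two plane fields differ by a generator of $\pi_3(S^2)$.
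\item[(c)] Two compact connected spin 3-manifolds with the same spin boundary differ by spin surgery on a link in the interior. This follows from $\Omega_3^{\mathrm{spin}}=0$ by handle trading.
\end{enumerate}

\begin{thm}\label{thm:hprinciple}
For every formal flow $\X$, the class $[\X]$ is the almost equivalence class of $\phi$.
\end{thm}
\begin{proof}
By Lemma \ref{lem:control}(1) and Theorem \ref{thm:twist}, this holds for $\X=\phi$. We show that any two formal flows have the same class.

A twist of weight one, or its inverse, is a Dehn surgery with coefficient $\pm1$ relative to the contact framing. The solid torus that is glued in is a neighborhood of a band, so it is tight. These two operations are therefore the contact $(\pm1)$-surgeries. Each is undone by the other, so both preserve the class by Proposition \ref{prop:class}.

A Legendrian flow determines a framing of $K$, whose first vector is $X$ and whose first two vectors span $\xi$. The knots in (b), placed in a Darboux ball, have rotation number zero. So they become admissible after a homotopy. Since $\pi_3(SO(3))\to\pi_3(S^2)$ is an isomorphism, we obtain a \emph{local move} that preserves the class, makes $\xi$ overtwisted, and changes the framing in a ball by a generator of $\pi_3(SO(3))$. Apply it to both flows in the same ball near $\partial K$, and keep that ball fixed from now on.

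By (a), a homotopy of framings between two such flows on the same manifold can be deformed, with fixed ends, to a path of Legendrian flows. By Gray's theorem, this path is a homotopy up to isotopy. So the class depends only on $K$ and on the homotopy class of its framing relative to the fixed part.

By (c), the first manifold is taken to the second by spin surgery on a link. Near each component, take the model of a band in which contact $(-1)$-surgery has the required coefficient. Exactly one spin structure on a neighborhood of the component extends over the new solid torus. Both the model and the given framing induce it, so they are homotopic there. By (a), we may assume that the flow equals the model near the link. Now perform the surgeries.

The two flows then live on the same manifold, with the same spin structure relative to the fixed part. So their framings differ by a map to $SO(3)$ that lifts to $S^3$ relative to that part, and the only obstruction to a homotopy is the degree of the lift. Applying the local move repeatedly to one of the two flows makes the degree zero.
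\end{proof}

\section{Proof of main theorem}

By Proposition \ref{prop:necessary}, only sufficiency remains. Let $\phi$ and $\phi'$ have isomorphic skeleta, through a homeomorphism $h$. The \textbf{core} $U$ of a nontrivial basic set is the union of the orbits that meet its enclosure.

\subsection{Matching the cores}

\begin{prop}\label{prop:match}
We can replace $\phi$ and $\phi'$ by almost equivalent Anosov flows, whose skeleta are still isomorphic, so that the following holds. For each nontrivial basic set there is an orbit equivalence $\Theta$ between neighborhoods of the closures of the two enclosures. It preserves the orientations of $E^s$ and $E^u$, and it matches boundary orbits and full annuli as $h$ does.
\end{prop}
\begin{proof}
First we make the holonomy of every orbit $\gamma\in\Gamma$ equal to $(x,y)\mapsto(x/2,2y)$. Take a Lyapunov form $Q$ and coordinates near $\gamma$ in which $X=\partial_\theta+v$ and $Q=dy^2-dx^2$ along $\gamma$. Put $v_1=(\log2)(y\partial_y-x\partial_x)$. Let $\chi$ be a function of the radius $r$, equal to $1$ near $0$, supported in $r<\epsilon$, and with $|r\chi'|<\epsilon$. Consider $X+s\chi(v_1-v)$ for $0\le s\le1$. Its transverse derivative is within $O(\epsilon)$ of a convex combination of $Dv$ and $Dv_1$. So $Q$ increases along each of these flows. They are all Anosov, hence orbit equivalent.

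Now choose contact structures that make both flows hyperbolic, and treat the nontrivial basic sets one at a time. Corresponding orbits of $\Gamma$ and $\Gamma'$ have isomorphic Legendrian neighborhoods, by maps that preserve orientations. These maps match the free separatrices. Choose fences that correspond near their sides. By Lemma \ref{lem:fence}, we can make the maps along rungs correspond as well. Then the identifications near the sides extend to diffeomorphisms of the sections that preserve rungs. Lifting them gives an isomorphism of Legendrian flows between neighborhoods of the frontiers of $Y$ and $Y'$.

So replacing $K$ by $K'$ turns $\phi$ into a formal flow $\X$ with enclosure $Y'$. It is controllable because $\phi'$ is. Let $B$ be a net of small mesh for both $\X$ and $\phi'$, with large weights. Theorem \ref{thm:hprinciple} gives $\X_B\sim\phi$ and $\phi'_B\sim\phi'$. These two flows agree near the closure of the enclosure. By Lemma \ref{lem:anosov}, their skeleta are those of $\phi$ and $\phi'$, and the other plugs are untouched.
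\end{proof}

If the flows are transitive, $\Theta$ is defined everywhere and we are done. From now on they are not.

\subsection{Extending over the wandering orbits}

Let $T$ be one of the tori. In $\widetilde T$, a \textbf{stable cell} is a lift of a closed leaf of $F^s$, or a strip between two consecutive such lifts. The leaves in a strip form a line. Unstable cells are defined in the same way. Compare \cite{BZ17} for the following lemma.

\begin{lem}\label{lem:cells}
If a stable cell meets an unstable cell, then each leaf of the first meets each leaf of the second exactly once.
\end{lem}
\begin{proof}
Two leaves meet at most once. Suppose a stable leaf meets an unstable strip. Its intersection with the strip maps monotonically to the line of unstable leaves. At each end, either it reaches the boundary of the strip, or its image in $T$ runs along or spirals onto a closed stable leaf inside the unstable annulus. In both cases it crosses infinitely many fundamental domains of that line. So it meets every leaf of the strip. Together with the symmetric statement, this proves the lemma.
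\end{proof}

\begin{prop}\label{prop:glue}
Flows as in the conclusion of Proposition \ref{prop:match} are almost equivalent.
\end{prop}
\begin{proof}
\emph{Step 1: the tori.} Fix a lift $\tilde h:\widetilde T\to\widetilde T'$. An \textbf{$s$-map} is a $\pi_1T$-equivariant bijection between the sets of stable leaves that matches cells as $\tilde h$ does and is a homeomorphism on each strip. By Definition \ref{def:skeleton}(2), it is an orientation-preserving homeomorphism of leaf spaces. Define \textbf{$u$-maps} symmetrically. The map $\tilde h$ preserves which cells meet. So by Lemma \ref{lem:cells}, an $s$-map and a $u$-map together define a homeomorphism $k_T:T\to T'$ preserving both oriented foliations.

On each full entrance annulus, $\Theta$ matches the leaves of $W^s(\Lambda)$ with those of $W^s(\Lambda')$, preserving their cyclic order. Choose an equivariant lift of this matching to the strips. Do the same on the full exit annuli.

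We construct $s$-maps by induction, from the last plug to the first. Let $T$ be an entrance torus of a plug whose exit tori already have $s$-maps. On free separatrices use $\tilde h$. On the other leaves of $W^s(\Lambda)$ use the chosen lifts. The remaining leaves lie in gaps or in empty annuli. Let $G$ be a lift of one of these, and let $G^+\subset\widetilde T^+$ be a lift of its image under transit. The stable leaves in $G$ correspond to the stable leaves of $\widetilde T^+$ that meet $G^+$.

If $G$ is a gap, the chosen lifts assign to $G$ and $G^+$ two lifted gaps $G'$ and $G'^+$. They correspond under transit, since $\Theta$ is an orbit equivalence. By Lemma \ref{lem:cells}, whether a stable leaf meets $G^+$ depends only on its cell and on the strip containing $G^+$. So the $s$-map of $T^+$ takes the leaves meeting $G^+$ to those meeting $G'^+$. Pulling it back gives an increasing map from the leaves of $G$ to those of $G'$.

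If $G$ is an empty annulus, put $G'=\tilde h(G)$ and $G'^+=\tilde h(G^+)$, and pull back in the same way. The result matches cells correctly because $h$ conjugates the transit maps.

These pieces form an $s$-map on $T$. Construct $u$-maps symmetrically, from the first plug to the last, with the same chosen lifts. On each $G$, the maps $k_T$ and $k_{T^+}$ agree under transit on stable leaves and on unstable leaves. So they conjugate all transit maps. They define a bijection $\kappa$ between the wandering orbits of the two flows.

\emph{Step 2: the basic sets.} Let $M^\circ$ be $M$ minus the boundary orbits and the trivial basic sets. Extend $\kappa$ to the orbits of $M^\circ$ by using $\Theta$ on the basic sets. We check that it is a local homeomorphism of transversals, compatible with holonomy.

Work in the orbit space of the universal cover of a core $U$. Each of its points lies in the lift of $\Lambda$, in a lifted full entrance annulus, or in a lifted full exit annulus. On the first, lift $\kappa$ by a lift $\widetilde\Theta$ of $\Theta$. On a lifted annulus, use the lift of $k_T$ that agrees with $\widetilde\Theta$ on the leaves of the lamination. These lifts agree on the gaps, and give an equivariant bijection.

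A stable leaf outside $W^s(\Lambda)$ lies in an exit annulus, where this bijection preserves the oriented foliations. A stable leaf in $W^s(\Lambda)$ consists of points of $\Lambda$ and of arcs crossing entrance annuli. The bijection maps these as $\widetilde\Theta$ does, and is increasing on each arc. So it takes every stable leaf increasingly onto a stable leaf, and the same holds for unstable leaves. It is therefore a homeomorphism.

\emph{Step 3: an orbit equivalence.} The cores and the saturations of the tori form an invariant open cover of $M^\circ$. On each of these sets there is a continuous map to $M'^\circ$ that sends orbits to orbits and induces $\kappa$, since such a map is a section of a bundle of lines. On overlaps the orbits are wandering, so two such maps differ by a continuous time shift. A partition of unity patches them together. Doing the same for $\kappa^{-1}$ shows that the result is a homotopy equivalence. It induces an equivariant homeomorphism, preserving the oriented foliations, between the orbit spaces of the universal covers of $M^\circ$ and $M'^\circ$.

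In these orbit spaces, a lift of a deleted orbit $\gamma$ appears as a bi-infinite sequence of separatrices in which consecutive ones bound a quadrant. The stabilizer of the sequence is the peripheral subgroup. Its longitude, given by the separatrices, fixes each term, and its meridian shifts the sequence by four. Our homeomorphism takes the oriented separatrices of $\gamma$ to those of $\gamma'$, so it matches these sequences. Hence it takes the meridian of $\gamma$ to the meridian of $\gamma'$ plus a multiple of the longitude, up to sign.

Perform Fried surgery on $\phi'$ along these slopes \cite{Fri83,Iak24}. The result is a topological Anosov flow $\phi''$ with $\phi''\sim\phi'$. The homeomorphism descends to the punctured orbit spaces of $\phi$ and $\phi''$, and extends over each puncture, quadrant by quadrant. By Barbot's theorem \cite{Bar95} (see \cite[Chapter 1]{BM25}), two topological Anosov flows are orbit equivalent if their bifoliated orbit spaces are equivariantly homeomorphic. So $\phi$ is orbit equivalent to $\phi''$.
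\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Combine Propositions \ref{prop:necessary}, \ref{prop:match} and \ref{prop:glue}.
\end{proof}

\end{document}
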